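# Exponential stability of the nonlinear filter is equivalent to detectability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bui and Rubenthaler proved that the filter of a scalar diffusion with bounded smooth drift and linear observations forgets its initial law at a polynomial rate. We prove exponential forgetting in any dimension, for nonlinear sensors, multiplicative noise, and drifts that may be unbounded or discontinuous. No ergodicity, convexity or small noise is assumed. In this class, exponential stability in Wasserstein distance holds if and only if the noiseless system is detectable. Detectability also gives exponential decay of relative entropy. For observable systems, any two initial laws are forgotten almost surely at a fixed exponential rate.

## 1. Introduction

Consider

$$dX_t=b(X_t)\,dt+\sigma(X_t)\,dV_t,\qquad dY_t=h(X_t)\,dt+dW_t,\qquad Y_0=0,$$

where $X_t\in\mathbb R^d$ and $V,W$ are independent standard Brownian motions of any finite dimensions. Under $\mathbb P^\mu$ the law of $X_0$ is $\mu$. The filter $\pi_t^\mu$ is the conditional law of $X_t$ given $\mathcal Y_t=\sigma(Y_s:s\le t)$. A superscript $x$ stands for $\delta_x$.

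We write $\|\mu-\nu\|=\sup_A|\mu(A)-\nu(A)|$. Relative entropy is $D(\mu|\nu)$, and the Wasserstein distances are $\mathcal W_1,\mathcal W_2$.

### 1.1 Previous results

- Bui and Rubenthaler [4] take $d=1$, $\sigma=1$, $h$ linear and nonzero, and $b\in C^1$ with $b,b'$ bounded. For sub-Gaussian $\mu$ and comparable $\nu$ (that is, $c\mu\le\nu\le C\mu$), they prove $\mathbb E^\mu\|\pi_t^\mu-\pi_t^\nu\|=O(t^{-\nu_0})$ for some $\nu_0>0$.
- Atar [2] obtains an exponential rate for ergodic signals with linear observations and small observation noise.
- Stannat [13] obtains explicit exponential rates without ergodicity. He assumes linear observations, a gradient structure and a convexity condition.
- Van Handel [14] allows any Lipschitz drift and any signal-to-noise ratio, for a class of bi-Lipschitz sensors. His convergence is in the bounded-Lipschitz distance and has no rate.
- Douc, Gassiat, Landelle and Moulines [6] obtain geometric rates for nonergodic models in discrete time, when the sensor is invertible up to a bounded error.
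- For linear $b,h$, Ocone and Pardoux [11] proved weak stability under detectability. Nguyen and Park [10] recently proved exponential stability in total variation and $\mathcal W_2$ for linear detectable models with nondegenerate additive noise and non-Gaussian priors.
- On finite state spaces, detectability criteria are due to van Handel [15]; see also Mehta [9].

### 1.2 New results

We assume the following throughout.

**(R) Regularity.** The matrix $\sigma$ is bounded and Lipschitz. We have $b=b_0+\sigma f$ and $h=h_0+h_1$, where $f,h_1$ are bounded Borel functions and $h_0$ is Lipschitz. The field $b_0$ is locally Lipschitz, and $\langle x-x',b_0(x)-b_0(x')\rangle\le L|x-x'|^2$ for some $L\ge0$.

**(N) Noise.** One of the following holds.

- (N1) $\sigma\sigma^{\mathsf T}\ge cI$ for some $c>0$.
- (N2) $\sigma$ is constant, $b_0(x)=Ax+\sigma f_0(x)$ with $f_0$ Lipschitz, and $(A,\sigma)$ is controllable.

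When $f=0$ the signal equation has a unique global strong solution. In general it is well posed in law, by Girsanov's theorem.

Let $\phi_t$ be the forward flow of $\dot x=b_0(x)$, which is $e^{Lt}$-Lipschitz. Put

$$\Delta_T(x,x')^2=\int_0^T|h_0(\phi_sx)-h_0(\phi_sx')|^2\,ds .$$

The system is **detectable** if there are $T,K>0$ and $\gamma\in[0,1)$ such that

$$|\phi_Tx-\phi_Tx'|\le\gamma|x-x'|+K\big(1+\Delta_T(x,x')\big)\quad\text{for all }x,x'.\tag{1}$$

It is **observable** if there are $T,K>0$ such that $|x-x'|\le K(1+\Delta_T(x,x'))$ for all $x,x'$. Observability implies (1) with $\gamma=0$.

Condition (1) is a large-scale form of the incremental detectability of Sontag and Wang [12]. It places no restriction at bounded distances.

**Theorem 1.** The system is detectable if and only if there are $C,\lambda>0$ such that

$$\mathbb E^x\,\mathcal W_1(\pi_t^x,\pi_t^{x'})\le Ce^{-\lambda t}(1+|x-x'|)\quad\text{for all }x,x'\text{ and }t\ge0.\tag{2}$$

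In that case $\lambda$ can be chosen so that the following also hold.

(a) For each $\alpha>0$ there is $C_\alpha$ such that, for all $\mu,\nu$, all $m\in\mathbb R^d$ and all $t\ge1$,

$$\mathbb E^\mu D(\pi_t^\mu|\pi_t^\nu)\le C_\alpha e^{-2\lambda t}\Big(1+\int|x-m|^2\,d\mu+\log\int e^{\alpha|x-m|^2}d\nu\Big).$$

(b) If $\mu,\nu$ have finite moments of order $\theta\in(0,1]$, then $\limsup_{t\to\infty}t^{-1}\log\|\pi_t^\mu-\pi_t^\nu\|\le-\theta\lambda$, $\mathbb P^\mu$-a.s.

Let $M_\nu(x)$ be the smallest radius of a closed ball about $x$ with $\nu$-mass at least $1/2$. For every $\nu$ we have $M_\nu(x)\le|x|+M_\nu(0)<\infty$.

**Theorem 2.** If the system is observable, there are $C,\lambda>0$ such that the following hold for all probability measures $\mu,\nu$.

(a) For $t\ge1$,

$$\mathbb E^\mu D(\pi_t^\mu|\pi_t^\nu)\le Ce^{-2\lambda t}\Big(1+\min\Big\{D(\mu|\nu),\ \mathcal W_2(\mu,\nu)^2,\ \int M_\nu^2\,d\mu\Big\}\Big).$$

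(b) For $t\ge0$ and $\theta\in(0,1]$, $\ \mathbb E^\mu\|\pi_t^\mu-\pi_t^\nu\|\le Ce^{-\theta\lambda t}\int(1+M_\nu)^\theta d\mu$.

(c) $\limsup_{t\to\infty}t^{-1}\log\|\pi_t^\mu-\pi_t^\nu\|\le-\lambda$, $\mathbb P^\mu$-a.s.

The model of [4] is a special case.

**Corollary 3.** Let $dX=f(X)dt+dV$ and $dY=\beta X\,dt+dW$ in $\mathbb R^d$, with $f$ bounded Borel and $\beta\ne0$. Then Theorem 2 applies. In particular, $\mathbb E^\mu\|\pi_t^\mu-\pi_t^\nu\|$ decays exponentially in each of these cases:

- $\mu,\nu$ are comparable, with no tail assumption;
- $\mu$ has a finite moment of some positive order, and $\nu$ is arbitrary.

If $|\beta|\ge\|f\|_\infty^2$, one can take $\lambda=c_d|\beta|$, where $c_d>0$ depends only on $d$.

Section 5 shows that the exponential scale, the order $|\beta|$ and the moment condition cannot be improved. It also shows that the theorems cover van Handel's class of diffusions when both noises are uniformly nondegenerate, and all bounded measurable perturbations of the linear models of [10].

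To my knowledge, both the equivalence in Theorem 1 and exponential stability for these classes are new. I do not compute the best $\lambda$, and the results concern observations generated by the model.

### 1.3 Standard facts

By the Kallianpur–Striebel formula [3], $\pi_t^\nu=U_t^\nu/Z_t^\nu$. The unnormalized filter $U_t^\nu$ is linear in $\nu$. Its mass $Z_t^\nu>0$ is the density of the law of $Y_{[0,t]}$ with respect to Wiener measure. Hence $\pi_t^\nu$ is defined $\mathbb P^\mu$-a.s. for every $\mu$. We use weakly right-continuous versions [14, Lemma 2.3].

We also use the *restart property*. Under $\mathbb P^\mu$ and given $\mathcal Y_s$, the pair $(\pi^\mu_{s+t},\pi^\nu_{s+t})_{t\ge0}$ is distributed as the pair of filters started from $(\pi_s^\mu,\pi_s^\nu)$, with true initial law $\pi_s^\mu$.

Set $R_\varepsilon(P|Q)=\int(dP/dQ)^\varepsilon dP$, with value $\infty$ unless $P\ll Q$. Both $R_\varepsilon$ and $D$ are jointly convex and do not increase under Markov kernels. Moreover $D\le\varepsilon^{-1}\log R_\varepsilon$. The *entropy inequality* states that, for $F\ge0$,

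$$\int F\,dP\le D(P|Q)+\log\int e^F\,dQ .$$

The constants $c,C$ may change from line to line.

## 2. A theorem for hidden Markov chains

In this section time is discrete. Let $E,\mathsf Y$ be Polish spaces and $P_x(dz,dy)$ a Markov kernel from $E$ to $E\times\mathsf Y$. Given the past $\mathcal F_{k-1}$ of both components, $(X_k,Y_k)$ has law $P_{X_{k-1}}$. Let $Q_n^\mu$ be the law of $(Y_1,\dots,Y_n)$ when $X_0\sim\mu$.

Assume there are measurable maps $v:E^2\to[0,\infty)$ and $\Phi:E\times\mathsf Y\to E$, with $v(m,m)=0$, and constants $\varepsilon\in(0,1]$, $\rho\in[0,1)$, $c_0\ge0$, such that for all $x,x',m$,

$$R_\varepsilon(P_x|P_{x'})\le e^{1+v(x,m)+v(x',m)},\tag{A1}$$

$$\int e^{v(z,\Phi(m,y))}P_x(dz,dy)\le e^{\rho v(x,m)+c_0}.\tag{A2}$$

Condition (A2) says that some recursive estimator tracks the signal.

Fix $\mu,\nu$ and $m_0=m$. Define $m_k=\Phi(m_{k-1},Y_k)$, $v_k=v(X_k,m_k)$, and

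$$G_k^\nu=\log\int e^{v(x,m_k)}\pi_k^\nu(dx),\qquad r_k=1+G_k^\mu+G_k^\nu,\qquad \eta_k=\|\pi_k^\mu-\pi_k^\nu\|.$$

**Theorem 4.** There are $C,\lambda_2>0$, depending only on $\varepsilon,\rho,c_0$, such that for $r_0<\infty$ and $n\ge1$,

$$\mathbb E^\mu D(\pi_n^\mu|\pi_n^\nu)\le Ce^{-\lambda_2n}r_0,\qquad \mathbb E^\mu r_n\le C(1+e^{-\lambda_2n}r_0).$$

We first prove exponential decay with the prefactor $e^{r_0}$. We then show that $r_k$ quickly enters a bounded set, which improves the prefactor to $r_0$.

### 2.1 Preliminaries

By (A1), the measures $P_x$ are mutually equivalent. Disintegrate one of them as $\Gamma_y(dz)\Gamma(dy)$ and write

$$P_x(dz,dy)=p(x,z,y)\,\Gamma_y(dz)\Gamma(dy),\qquad g(x,y)=\int p(x,z,y)\,\Gamma_y(dz).$$

We choose $p$ jointly measurable. After changes on null sets, $p$ and $g$ are positive and finite everywhere.

Given $y=(y_1,\dots,y_n)$, the conditional law of the signal path is

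$$\Pi_y^\mu(d\mathbf x)=\frac1{Z^\mu(y)}\,\mu(dx_0)\prod_{k=1}^np(x_{k-1},x_k,y_k)\,\Gamma_{y_k}(dx_k),$$

where $Z^\mu=dQ_n^\mu/d\Gamma^{\otimes n}$ is positive and finite almost everywhere. The law of $x_n$ under $\Pi_y^\mu$ is $\pi_n^\mu$.

The measure $Q_n^\mu$ is the image of $\mu P$ under a kernel that does not depend on $\mu$. So (A1) and convexity give

$$R_\varepsilon(Q_n^\mu|Q_n^\nu)\le e^{r_0},\qquad D(Q_n^\mu|Q_n^\nu)\le D(\mu P|\nu P)\le r_0/\varepsilon.\tag{3}$$

By (A2), $\mathbb E^\nu[e^{v_{k+1}}|\mathcal F_k]\le e^{\rho v_k+c_0}$. Since $e^{G_k^\nu}=\mathbb E^\nu[e^{v_k}|\mathcal Y_k]$, Jensen's inequality also gives $\mathbb E^\nu[e^{G^\nu_{k+1}}|\mathcal Y_k]\le e^{\rho G_k^\nu+c_0}$.

Put $c_1=c_0/(1-\rho)$. Iterating the first of these bounds with Jensen's inequality yields

$$\mathbb E^\nu e^{G_n^\nu}=\mathbb E^\nu e^{v_n}\le e^{c_1}\int e^{\rho^nv(x,m)}\nu(dx).\tag{4}$$

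For either choice $\xi_k=v_k$ or $\xi_k=G_k^\nu$, the process $\exp(\xi_n+(1-\rho)\sum_{k<n}\xi_k-c_0n)$ is a $\mathbb P^\nu$-supermartingale in the corresponding filtration. Hence

$$\mathbb E^\nu\exp\Big((1-\rho)\sum_{k<n}\xi_k\Big)\le e^{G_0^\nu+c_0n}.\tag{5}$$

Both (4) and (5) also hold with $\mu$ in place of $\nu$.

### 2.2 Switching two paths

The use of two independent copies of the conditioned signal follows [8, 6]. We exchange their tails, in the manner of Karlin and McGregor [7]. For paths $\mathbf x,\mathbf x'$ put

$$\omega_k=\frac{p(x'_{k-1},x_k,y_k)}{p(x_{k-1},x_k,y_k)},\qquad \omega_k'=\frac{p(x_{k-1},x'_k,y_k)}{p(x'_{k-1},x'_k,y_k)},\qquad t_k=\frac{1-\omega_k\omega_k'}{1+\omega_k\omega_k'}.$$

**Lemma 5.** For almost every $y$, $\displaystyle\ \eta_n\le\int\prod_{k=1}^n|t_k|\;\Pi_y^\mu(d\mathbf x)\Pi_y^\nu(d\mathbf x')$.

*Proof.* Let $w$ be the density of $\Pi_y^\mu\otimes\Pi_y^\nu$ with respect to $\mu(dx_0)\nu(dx_0')\prod_k\Gamma_{y_k}(dx_k)\Gamma_{y_k}(dx'_k)$. For $1\le k\le n$, let $S_k$ exchange $(x_j)_{j\ge k}$ with $(x'_j)_{j\ge k}$. This involution preserves the reference measure, and

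$$w\circ S_k=\omega_k\omega_k'\,w,\qquad t_k\circ S_k=-t_k,\qquad t_j\circ S_k=t_j\quad(j>k).$$

Fix a Borel set $A$ and put $\Psi_k=(1_A(x_n)-1_A(x_n'))\prod_{j>k}t_j$. Under $S_k$, the function $\Psi_k$ is odd and $t_k\Psi_k$ is even. Therefore

$$\int w\Psi_k=\frac12\int(w-w\circ S_k)\Psi_k=\frac12\int(w+w\circ S_k)\,t_k\Psi_k=\int w\Psi_{k-1}.$$

Thus $\pi_n^\mu(A)-\pi_n^\nu(A)=\int w\Psi_n=\int w\Psi_0$, and $|\Psi_0|\le\prod_k|t_k|$. ∎

**Proposition 6.** There is $\lambda_1>0$, depending only on $\varepsilon,\rho,c_0$, such that $\mathbb E^\mu\eta_n\le10\,e^{r_0-\lambda_1n}$.

*Proof.* Consider the subprobability measure

$$\mathbb M=(Q_n^\mu\wedge Q_n^\nu)(dy)\,\Pi_y^\mu(d\mathbf x)\,\Pi_y^\nu(d\mathbf x').$$

Its $(\mathbf x,y)$-marginal is at most $\mathbb P^\mu$, and its $(\mathbf x',y)$-marginal is at most $\mathbb P^\nu$. We show that, outside a set of exponentially small measure, a quarter of the $|t_k|$ are bounded away from $1$.

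*Step 1: typical paths.* Put

$$\ell(\mathbf x,y)=\prod_{k=1}^ng(x_{k-1},y_k),\qquad B=\frac{c_0+1}{1-\rho},\qquad B'=1+\frac{2+B}\varepsilon .$$

Call $(\mathbf x,y)$ *$\mu$-typical* if

$$\sum_{k<n}v(x_k,m_k)\le Bn\quad\text{and}\quad \ell(\mathbf x,y)\le e^{B'n}Z^\mu(y).$$

Let $\hat\ell(y)=\prod_kg(m_{k-1},y_k)$. We apply Markov's inequality three times under $\mathbb P^\mu$.

- By (5), $\sum_{k<n}v_k\le Bn$ except with probability at most $e^{G_0^\mu-n}$.
- Integrating $y_n,\dots,y_1$ in turn shows that $\hat\ell$ is a probability density. So $\mathbb E^\mu[\hat\ell/Z^\mu]=1$, and $\hat\ell\le e^nZ^\mu$ except with probability at most $e^{-n}$.
- By (A1) with $x'=m=m_{k-1}$, the $\mathcal F_{k-1}$-conditional mean of $\big(g(X_{k-1},Y_k)/g(m_{k-1},Y_k)\big)^\varepsilon$ is at most $e^{1+v_{k-1}}$. So $(\ell/\hat\ell)^\varepsilon\exp(-n-\sum_{k<n}v_k)$ has mean at most $1$. It is at most $e^n$ except with probability at most $e^{-n}$.

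These three bounds together imply typicality. The same argument applies to $\nu$. Hence, outside a set of $\mathbb M$-measure at most $6e^{r_0-n}$, the pair $(\mathbf x,y)$ is $\mu$-typical and $(\mathbf x',y)$ is $\nu$-typical.

*Step 2: comparison with an adapted second path.* Call $k\in\{1,\dots,n\}$ *close* if

$$v(x_{k-1},m_{k-1})+v(x'_{k-1},m_{k-1})\le8B .$$

For $\Lambda>1$ to be chosen, call $k$ *bad* if it is close and $\omega_k\notin[\Lambda^{-1},\Lambda]$. Define the probability measure

$$\widetilde{\mathbb P}=\mu(dx_0)\nu(dx_0')\prod_{k=1}^nP_{x_{k-1}}(dx_k,dy_k)\,\frac{p(x'_{k-1},x'_k,y_k)}{g(x'_{k-1},y_k)}\,\Gamma_{y_k}(dx_k').$$

By the formula for $\Pi_y^\nu$,

$$\mathbb M\le\mathbb P^\mu(d\mathbf x,dy)\,\Pi_y^\nu(d\mathbf x')=\frac{\ell(\mathbf x',y)}{Z^\nu(y)}\,\widetilde{\mathbb P}.$$

So $\mathbb M\le e^{B'n}\widetilde{\mathbb P}$ on the set where $(\mathbf x',y)$ is $\nu$-typical.

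Under $\widetilde{\mathbb P}$, given all coordinates with index less than $k$, the pair $(x_k,y_k)$ has law $P_{x_{k-1}}$. Also $\omega_k=(dP_{x'_{k-1}}/dP_{x_{k-1}})(x_k,y_k)$, so $\omega_k$ has conditional mean $1$. If $k$ is close, (A1) bounds the conditional mean of $\omega_k^{-\varepsilon}$ by $e^{1+8B}$. The conditional probability that $k$ is bad is therefore at most

$$s=\Lambda^{-1}+e^{1+8B}\Lambda^{-\varepsilon}.$$

The constants $B,B'$ do not depend on $\Lambda$, so we can fix $\Lambda$ with $2s^{1/4}\le e^{-B'-1}$. A union bound over sets of indices gives

$$\widetilde{\mathbb P}(\text{at least }n/4\text{ indices are bad})\le2^ns^{n/4}\le e^{-(B'+1)n}.$$

The part of this event on which $(\mathbf x',y)$ is $\nu$-typical thus has $\mathbb M$-measure at most $e^{-n}$. Exchanging the roles of $(\mu,\mathbf x)$ and $(\nu,\mathbf x')$ gives the same bound for the $\omega'_k$.

*Step 3: conclusion.* If both paths are typical, at most $n/4$ indices fail to be close. So, outside a set of $\mathbb M$-measure at most $8e^{r_0-n}$, at least $n/4$ indices satisfy $\omega_k,\omega_k'\in[\Lambda^{-1},\Lambda]$. For those indices, $|t_k|\le(\Lambda^2-1)/(\Lambda^2+1)$. Lemma 5 gives

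$$\int\eta_n\,d(Q_n^\mu\wedge Q_n^\nu)\le9e^{r_0-\lambda_0n},\qquad\lambda_0=\min\Big\{1,\frac14\log\frac{\Lambda^2+1}{\Lambda^2-1}\Big\}.$$

Let $u\ge1$. On $\{dQ_n^\mu/dQ_n^\nu\le u\}$ we have $Q_n^\mu\le u\,(Q_n^\mu\wedge Q_n^\nu)$. By (3), the complement has $Q_n^\mu$-measure at most $u^{-\varepsilon}e^{r_0}$. Taking $u=e^{\lambda_0n/2}$ proves the claim with $\lambda_1=\varepsilon\lambda_0/2$. ∎

### 2.3 Proof of Theorem 4

Under $\mathbb P^\mu$, the triple $(\pi_k^\mu,\pi_k^\nu,m_k)$ is a homogeneous Markov chain for $(\mathcal Y_k)$. Indeed, it is updated by a fixed function of its current value and $Y_{k+1}$, and $Y_{k+1}$ has conditional law $Q_1^{\pi_k^\mu}$.

*Step 1: a drift inequality.* The entropy inequality and (4) give, even if $r_0=\infty$,

$$\mathbb E^\mu r_n\le1+2c_1+D(Q_n^\mu|Q_n^\nu)+\log\int e^{\rho^nv(x,m)}d\mu+\log\int e^{\rho^nv(x,m)}d\nu.\tag{6}$$

Apply the entropy inequality to (5) as well, and use (3). We obtain $C_1\ge1$ such that, for all $n$,

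$$\mathbb E^\mu r_n\le C_1r_0,\qquad\sum_{k<n}\mathbb E^\mu r_k\le C_1(r_0+n).$$

By the Markov property, the first bound gives $\mathbb E^\mu r_N\le C_1\mathbb E^\mu r_k$ for every $k<N$. Averaging over $k$, as in Datko's argument for semigroups, yields $\mathbb E^\mu r_N\le C_1^2(r_0/N+1)$.

Put $r_*=4C_1^2$ and fix an integer $N\ge r_*$. Then $\mathbb E^\mu r_N\le r_0/2$ whenever $r_0>r_*$. Let $\tau=\min\{i\ge0:r_{iN}\le r_*\}$. Induction gives $\mathbb E^\mu[r_{jN};\tau>j]\le2^{-j}r_0$, and hence

$$\mathbb E^\mu[r_n;\tau>j]\le C_12^{-j}r_0\qquad(n\ge jN).\tag{7}$$

*Step 2: starting from $r_0\le r_*$.* Hölder's inequality, (3) and (4) bound $\mathbb E^\mu\exp(\frac\varepsilon{1+\varepsilon}G_n^\nu)$ uniformly in $n$. By (4), $\mathbb E^\mu e^{G_n^\mu}$ is bounded too. So $\mathbb E^\mu r_n^2\le C$. Proposition 6 and Cauchy–Schwarz then give

$$\mathbb E^\mu[\sqrt{\eta_n}\,r_n]\le Ce^{-\lambda_1n/2}.$$

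*Step 3: general $r_0$.* Take $j=\lfloor n/(2N)\rfloor$. On $\{\tau>j\}$ use (7) and $\eta_n\le1$. On $\{\tau\le j\}$ restart at time $\tau N\le n/2$ and use Step 2. For some $\lambda_2>0$ this gives

$$\mathbb E^\mu r_n\le C(1+e^{-\lambda_2n}r_0),\qquad\mathbb E^\mu[\sqrt{\eta_n}\,r_n]\le Ce^{-\lambda_2n}r_0.\tag{8}$$

*Step 4: relative entropy.* Suppose $\eta=\|\mu-\nu\|>0$. Write $\mu=\mu\wedge\nu+\eta\tilde\mu$ and $\nu=\mu\wedge\nu+\eta\tilde\nu$. Then $\tilde\mu\le\mu/\eta$ and $\tilde\nu\le\nu/\eta$ are probability measures. The chain rule, convexity, and (3) for $\tilde\mu,\tilde\nu$ give

$$\mathbb E^\mu D(\pi_1^\mu|\pi_1^\nu)\le D(\mu P|\nu P)\le\eta\,D(\tilde\mu P|\tilde\nu P)\le\frac\eta\varepsilon\Big(r_0+2\log\frac1\eta\Big)\le\frac3\varepsilon\sqrt\eta\,r_0 .$$

The resulting bound is trivial for $\eta=0$. Apply it conditionally at time $n-1$ and use (8). ∎

## 3. Verifying the hypotheses for diffusions

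Let $P_x^T$ be the law of $(X_T,Y_{[0,T]})$ under $\mathbb P^x$. Constants in this section may depend on $T$. They depend on $f,h_1$ only through their sup norms.

**Lemma 7.** Let $\zeta=\sup_{t\le T}|X_t-\phi_tX_0|$. Then $\sup_x\mathbb E^xe^{c\zeta^2}\le C$ for some $c>0$.

*Proof.* Put $\psi_t=(1+|X_t-\phi_tx|^2)^{1/2}$. Itô's formula and (R) give $d\psi_t\le(L\psi_t+C)dt+dM_t$, where $M$ is a continuous martingale with $\langle M\rangle_T\le C$. By Gronwall's lemma, $\zeta\le C(1+\sup_{t\le T}|M_t|)$. This supremum has Gaussian tails. ∎

The next lemma gives (A1). Its proof adapts the coupling by change of measure of [1, 16] so that it includes the observation path.

**Lemma 8.** For each $T>0$ there are $C,\varepsilon_0>0$ such that

$$R_\varepsilon(P_x^T|P_{x'}^T)\le e^{\varepsilon C(1+|x-x'|^2)}\qquad(0<\varepsilon\le\varepsilon_0).$$

*Proof.* It suffices to find $q>1$ such that, for all measurable $F\ge0$,

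$$(P_x^TF)^q\le e^{C(1+|x-x'|^2)}P_{x'}^T(F^q).\tag{9}$$

Duality then gives the claim for $\varepsilon_0=1/(q-1)$, and Jensen's inequality gives it for smaller $\varepsilon$.

Let $\bar P_x$ be the kernel obtained by setting $f=0$ and $h_1=0$. Girsanov's theorem and Cauchy–Schwarz give $(P_x^TF)^2\le C\bar P_x(F^2)$ and $(\bar P_xF)^2\le CP_x^T(F^2)$. So (9) for $\bar P$ with exponent $q$ implies (9) for $P^T$ with exponent $4q$. We may therefore assume $f=0$ and $h_1=0$.

Start $X$ at $x$. We construct adapted processes $X'$ and $u^1$ on $[0,T)$ with

$$dX'=b(X')dt+\sigma(X')(dV+u^1dt),\qquad X_0'=x',\qquad\liminf_{t\uparrow T}|X_t-X_t'|=0.$$

With $u=(u^1,h(X)-h(X'))$, they will also satisfy

$$\mathbb E\exp\Big(c\int_0^T|u|^2dt\Big)\le e^{C|x-x'|^2}.\tag{10}$$

*Case (N2).* By controllability there are deterministic $z,w$ with $\dot z=Az+\sigma w$, $z_0=x'-x$, $z_T=0$ and $|z_t|+|w_t|\le C|x-x'|$. Take $X'=X+z$ and $u^1=w+f_0(X)-f_0(X')$. Then $|u|\le C|x-x'|$, which gives (10).

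*Case (N1).* Put $z=X-X'$, where $X'$ solves

$$dX'=b(X')dt+\sigma(X')dV+\frac{k\,(X-X')}{T-t}\,dt .$$

By (R), the solution exists on $[0,T)$. It has the required form with $u^1=\sigma^{\mathsf T}(\sigma\sigma^{\mathsf T})^{-1}(X')\,kz/(T-t)$.

By (R), $2\langle z,b(X)-b(X')\rangle+\|\sigma(X)-\sigma(X')\|_{\rm HS}^2\le L'|z|^2$ for some $L'$. Choose $2k=2+L'T$. Itô's formula for $|z_t|^2/(T-t)$ gives

$$I_t:=\int_0^t\frac{|z_s|^2}{(T-s)^2}\,ds\le\frac{|z_0|^2}T+M_t,$$

where $M$ is a local martingale. Since $\sigma$ is bounded, $\langle M\rangle_t\le C_2I_t$ for some $C_2>0$. The supermartingale $\exp(M_t/C_2-\langle M\rangle_t/(2C_2^2))$ is therefore at least $\exp(I_t/(2C_2)-|z_0|^2/(C_2T))$. Hence

$$\mathbb Ee^{I_T/(2C_2)}\le e^{|z_0|^2/(C_2T)}.$$

Finiteness of $I_T$ forces $\liminf_{t\uparrow T}|z_t|=0$. Since $\int_0^T|u|^2dt\le CI_T$, (10) follows.

*Change of measure.* Let $\mathcal E=\exp(-\int_0^Tu\cdot d(V,W)-\frac12\int_0^T|u|^2dt)$. Stop $u$ when $\int|u|^2dt$ reaches $j$, and apply Girsanov's theorem to the stopped shift of $(V,W)$.

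On $\{\int_0^T|u|^2dt<j\}$, the solution from $x'$ driven by the shifted noises equals $X'$ on $[0,T)$, by pathwise uniqueness. It therefore ends at $X_T$ and has observation path $Y$. Letting $j\to\infty$ gives $\mathbb E[\mathcal E\,F(X_T,Y)^q]\le P_{x'}^T(F^q)$.

With $\varepsilon=1/(q-1)$, Hölder's inequality yields

$$(P_x^TF)^q\le P_{x'}^T(F^q)\,(\mathbb E\,\mathcal E^{-\varepsilon})^{q-1}.$$

By Cauchy–Schwarz and the exponential supermartingale,

$$(\mathbb E\,\mathcal E^{-\varepsilon})^2\le\mathbb E\exp\Big((2\varepsilon^2+\varepsilon)\int_0^T|u|^2dt\Big).$$

For large $q$, (10) now gives (9). ∎

The next lemma gives (A2). The estimator is a moving-horizon least-squares estimator restricted to a lattice.

**Lemma 9.** If the system is detectable, there are $T\ge1$, $a>0$, $c_0$ and a measurable $\Phi$ such that, with $\rho=1/2$,

$$\mathbb E^x\exp\big(a|X_T-\Phi(m,Y_{[0,T]})|^2\big)\le\exp\big(\rho a|x-m|^2+c_0\big)\quad\text{for all }x,m.$$

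If the system is observable, the same holds with $\rho=0$.

*Proof.* Iterating (1) gives (1) with parameters $(nT,\gamma^n,K/(1-\gamma))$. So we may take $T\ge1$ and $\gamma=1/8$. In the observable case take $T\ge1$ and $\gamma=0$ instead. Put $\kappa=(\gamma/K)^2$.

For $u\in\mathbb Z^d$, let $H_u(s)=h_0(\phi_su)$ and

$$J(u)=\int_0^TH_u\cdot dY-\tfrac12\|H_u\|_2^2-\kappa|u-m|^2,$$

where $\|\cdot\|_2$ is the norm of $L^2[0,T]$. Each $H_u$ is Lipschitz in time, so the integral is defined for every continuous path. Let $\hat u$ be the first maximizer of $J$ in a fixed enumeration of $\mathbb Z^d$, or $0$ if there is none. Set $\Phi(m,Y)=\phi_T\hat u$.

Work under $\mathbb P^x$, and let $u_0$ be a lattice point nearest to $x$. Then $dY=(H_{u_0}+\chi)dt+dW$, where $\|\chi\|_2\le C(1+\zeta)$. Put

$$S(u)^2=\Delta_T(u,u_0)^2+\kappa|u-u_0|^2,\qquad\xi_u=\int_0^T(H_u-H_{u_0})\cdot dW,$$

and let $\Xi=\sup_u(\xi_u-S(u)^2/8)\ge0$.

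We have $S(u)\ge c|u-u_0|-C$, either because $\kappa>0$ or by observability. The variable $\xi_u$ is centred Gaussian with variance at most $S(u)^2$. Hence, uniformly in $x$,

$$\mathbb E^xe^{\Xi/8}\le\sum_{u\in\mathbb Z^d}e^{-S(u)^2/128}\le C.$$

Expanding $J$ and using $|u-m|^2\ge\frac12|u-u_0|^2-|u_0-m|^2$, we find

$$\begin{aligned}J(u)-J(u_0)&\le-\tfrac12S(u)^2+S(u)\|\chi\|_2+\xi_u+2\kappa|u_0-m|^2\\&\le-\tfrac14S(u)^2+2\|\chi\|_2^2+\Xi+2\kappa|u_0-m|^2.\end{aligned}$$

So a maximizer exists almost surely, and

$$S(\hat u)^2\le8\kappa|u_0-m|^2+8\|\chi\|_2^2+4\Xi .$$

By (1), $|\phi_T\hat u-\phi_Tu_0|\le K+\sqrt2KS(\hat u)$. Also $|X_T-\phi_Tu_0|\le\zeta+C$. Therefore

$$|X_T-\Phi(m,Y)|\le4\gamma|x-m|+C(1+\zeta+\sqrt\Xi).$$

The square of the right side is at most $32\gamma^2|x-m|^2+C(1+\zeta^2+\Xi)$. For small $a$, Lemma 7 and Cauchy–Schwarz give the claim with $\rho=32\gamma^2$. ∎

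## 4. Proofs of Theorems 1 and 2

Until Section 4.4, assume detectability and take $T,a,\rho,\Phi$ from Lemma 9. We apply Section 2 to the chain $X_{kT}$, with $k$-th observation $(Y_{(k-1)T+s}-Y_{(k-1)T})_{s\le T}$ and $v(x,m)=a|x-m|^2$.

Lemma 9 is (A2). Since $|x-x'|^2\le2|x-m|^2+2|x'-m|^2$, Lemma 8 gives (A1) for small $\varepsilon$. So Theorem 4 applies. Set $\lambda=\lambda_2/(2T)$.

### 4.1 Entropy and total variation

Put $\mathcal D(\mu,\nu)=D(\mu P^1|\nu P^1)$. For $t\ge1$, the chain rule and data processing give

$$D\big(\mathbb P^\mu|_{\mathcal Y_t}\,\big|\,\mathbb P^\nu|_{\mathcal Y_t}\big)+\mathbb E^\mu D(\pi_t^\mu|\pi_t^\nu)=D(\mu P^t|\nu P^t)\le\mathcal D(\mu,\nu).\tag{11}$$

For every $t\ge0$ the left side is at most $D(\mu|\nu)$. By restarting, $t\mapsto\mathbb E^\mu D(\pi_t^\mu|\pi_t^\nu)$ is therefore nonincreasing, as observed in [5].

Fix $k\ge1$. For $t\ge(k+1)T$, restart at time $kT$ and use Theorem 4 and this monotonicity. For smaller $t$, use (11). We obtain

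$$\mathbb E^\mu D(\pi_t^\mu|\pi_t^\nu)\le C_ke^{-2\lambda t}\big(\mathcal D(\mu,\nu)+\mathbb E^\mu r_k\big)\qquad(t\ge1).$$

By (6) and (11), after enlarging $C_k$, the right side is at most

$$C_ke^{-2\lambda t}\Big(1+\mathcal D(\mu,\nu)+\log\int e^{a\rho^k|x-m|^2}d\mu+\log\int e^{a\rho^k|x-m|^2}d\nu\Big).\tag{12}$$

Next, we have three bounds on $\mathcal D=\mathcal D(\mu,\nu)$:

$$\mathcal D\le D(\mu|\nu),\qquad\mathcal D\le C(1+\mathcal W_2(\mu,\nu)^2),\qquad\mathcal D\le C\Big(1+\int M_\nu^2\,d\mu\Big).\tag{13}$$

The first is data processing. The second follows from Lemma 8 and convexity. For the third, let $\nu'$ be $\nu$ conditioned on the closed ball of radius $M_\nu(x)$ about $x$. Since $\nu\ge\nu'/2$,

$$\mathcal D(\delta_x,\nu)\le\log2+\mathcal D(\delta_x,\nu')\le C(1+M_\nu(x)^2).$$

Convexity in $\mu$ completes the proof of (13).

Finally, $\pi_t^\mu=\mathbb E^\mu[\pi_t^{X_0}|\mathcal Y_t]$. Convexity therefore gives

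$$\mathbb E^\mu D(\pi_t^\mu|\pi_t^\nu)\le\int\mathbb E^xD(\pi_t^x|\pi_t^\nu)\,\mu(dx),\tag{14}$$

and the same inequality holds for total variation.

*Proof of Theorem 1(a).* By (14), we may take $\mu=\delta_x$. Choose $k$ with $a\rho^k\le\alpha$ in (12). Then use the second bound in (13) and Jensen's inequality $\alpha\int|z-m|^2d\nu\le\log\int e^{\alpha|z-m|^2}d\nu$. ∎

*Proof of Theorem 2(a).* Here $\rho=0$, so both logarithms in (12) vanish. Apply (13). ∎

*Proof of Theorem 2(b).* Part (a) and Pinsker's inequality give

$$\mathbb E^x\|\pi_t^x-\pi_t^\nu\|\le\min\{1,Ce^{-\lambda t}(1+M_\nu(x))\}.$$

Use $\min\{1,s\}\le s^\theta$ and the total variation form of (14). ∎

### 4.2 Almost sure convergence

For a Borel set $A$, linearity of the unnormalized filter gives

$$\pi_t^\mu(A)-\pi_t^\nu(A)=\frac{(U_t^\mu-U_t^\nu)\big(1_A-\pi_t^\nu(A)\big)}{Z_t^\mu}.$$

Hence $\|\pi_t^\mu-\pi_t^\nu\|\le Z_t^{|\mu-\nu|}/Z_t^\mu$. The right side is a nonnegative $\mathbb P^\mu$-martingale with mean $2\|\mu-\nu\|$. Doob's inequality and a restart at time $n$ give

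$$\mathbb P^\mu\Big(\sup_{t\ge n}\|\pi_t^\mu-\pi_t^\nu\|>s\Big)\le\frac2s\,\mathbb E^\mu\|\pi_n^\mu-\pi_n^\nu\|.$$

The supremum may be taken over rational times, since the filters are weakly right-continuous and total variation is weakly lower semicontinuous. By Borel–Cantelli, exponential decay in mean thus implies almost sure decay with the same exponent.

*Proof of Theorem 2(c).* Apply Theorem 2(b) with true law $\delta_x$ and $\theta=1$. Under $\mathbb P^x$, both $\pi_t^\mu$ and $\pi_t^\nu$ approach $\pi_t^x$ almost surely with exponent at least $\lambda$. Use the triangle inequality and integrate over $\mu(dx)$. ∎

*Proof of Theorem 1(b).* Apply Theorem 1(a) to the pair $(\delta_x,\delta_0)$ and argue as for Theorem 2(b). This gives

$$\mathbb E^\mu\|\pi_t^\mu-\pi_t^0\|\le Ce^{-\theta\lambda t}\int(1+|x|)^\theta d\mu .$$

So $\pi_t^\mu$ approaches $\pi_t^0$ with exponent at least $\theta\lambda$, $\mathbb P^\mu$-a.s. The same holds for $\pi_t^\nu$, $\mathbb P^\nu$-a.s.

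By Lemma 8, $\mu P^1$ and $\nu P^1$ are equivalent. By the Markov property, so are the laws of the entire observation path under $\mathbb P^\mu$ and $\mathbb P^\nu$. Both statements therefore hold $\mathbb P^\mu$-a.s. ∎

### 4.3 Detectability implies (2)

Let $s\le T$. We have $|X_s-\phi_sm|\le e^{LT}|X_0-m|+\zeta$. For small $c$, Lemma 7 gives $\mathbb E^\nu e^{c|X_s-\phi_sm|^2}\le Ce^{G_0^\nu}$, and likewise for $\mu$. Conditional Jensen, the entropy inequality and (3) then give

$$\mathbb E^\mu\int|z-\phi_sm|^2(\pi_s^\mu+\pi_s^\nu)(dz)\le Cr_0.$$

Now take $\mu=\delta_x$, $\nu=\delta_{x'}$ and $m=x$. Write $t=nT+s$ with $0\le s<T$, and put $w=e^{-2\lambda t}(1+|x-x'|^2)$. Restarting at $nT$ and using Theorem 4,

$$\mathbb E^x\int|z-\phi_sm_n|^2(\pi_t^x+\pi_t^{x'})(dz)\le C(1+w).$$

Let $\mathsf H^2=\int\big(\sqrt{d\pi_t^x}-\sqrt{d\pi_t^{x'}}\big)^2$ be the squared Hellinger distance. It satisfies $\mathsf H^2\le\min\{2,D(\pi_t^x|\pi_t^{x'})\}$. Theorem 1(a) gives $\mathbb E^x\mathsf H^2\le C\min\{1,w\}$ for $t\ge1$, and this bound is trivial for $t<1$.

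By Cauchy–Schwarz,

$$\mathcal W_1(\pi_t^x,\pi_t^{x'})\le\int|z-\phi_sm_n|\,d|\pi_t^x-\pi_t^{x'}|\le\mathsf H\Big(2\int|z-\phi_sm_n|^2d(\pi_t^x+\pi_t^{x'})\Big)^{1/2}.$$

Hence $(\mathbb E^x\mathcal W_1)^2\le C(1+w)\min\{1,w\}\le2Cw$, which is (2). ∎

### 4.4 The bound (2) implies detectability

Choose $T$ so that $Ce^{-\lambda T}\le1/2$ in (2). Let $\bar\pi^x$ be the mean of $\pi_T^x$. Lemma 7 and conditional Jensen give

$$\sup_x\mathbb E^xe^{c|\bar\pi^x-\phi_Tx|^2}\le C.\tag{15}$$

Let $X,X'$ be independent signals started at $x,x'$. Convexity, the Cameron–Martin formula and Lemma 7 give

$$D\big(\mathbb P^x|_{\mathcal Y_T}\,\big|\,\mathbb P^{x'}|_{\mathcal Y_T}\big)\le\tfrac12\,\mathbb E\int_0^T|h(X_s)-h(X'_s)|^2ds\le C(1+\Delta_T(x,x')^2).$$

By the entropy inequality and (15) at $x'$,

$$\mathbb E^x|\bar\pi^{x'}-\phi_Tx'|\le C(1+\Delta_T(x,x')).$$

Also $\mathbb E^x|\bar\pi^x-\phi_Tx|\le C$ and $|\bar\pi^x-\bar\pi^{x'}|\le\mathcal W_1(\pi_T^x,\pi_T^{x'})$. The triangle inequality gives

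$$|\phi_Tx-\phi_Tx'|\le\tfrac12(1+|x-x'|)+C(1+\Delta_T(x,x')),$$

which is (1). This completes the proof of Theorem 1. ∎

## 5. Examples and sharpness

In each example, arbitrary bounded Borel perturbations $f,h_1$ may be added.

**Arbitrary Lipschitz drift.** Let $b_0$ be Lipschitz, and suppose $|h_0(x)-h_0(x')|\ge c|x-x'|-C$. Since $|\phi_sx-\phi_sx'|\ge e^{-Cs}|x-x'|$, the system is observable, however small $c>0$ is. This gives an exponential rate for the models of [14, Section 3.4] with uniformly nondegenerate noises.

**Partial observations.** Suppose that, for some positive definite matrix $S$,

$$\langle S(x-x'),b_0(x)-b_0(x')\rangle\le-c|x-x'|^2+C\big(1+|h_0(x)-h_0(x')|^2\big).$$

Gronwall's lemma gives (1) for large $T$. This covers $b_0(x)=x-|x|^2x$ with any Lipschitz sensor. It also covers $b_0(x)=Ax$ and $h_0(x)=Hx$ whenever $A-BH$ is Hurwitz for some matrix $B$, which is classical linear detectability. In that case take $S$ to solve the Lyapunov equation for $A-BH$.

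**Observed position, hidden velocity.** Let $dX^1=X^2dt$, $dX^2=f_0(X)dt+dV$ and $dY=X^1dt+dW$, with $f_0$ Lipschitz. Then (N2) holds. The difference $z$ of two noiseless trajectories satisfies $z_s^1=z_0^1+sz_0^2+O(s^2|z_0|)$. So $\Delta_T\ge(cT^{3/2}-CT^{5/2})|z_0|$ for $T\le1$. Taking $T$ small shows that the system is observable.

**Proof of Corollary 3.** Here $b_0=0$ and $\Delta_1(x,x')=|\beta||x-x'|$, so the system is observable. Comparable laws satisfy $D(\mu|\nu)<\infty$, so the first case follows from Theorem 2(a) and Pinsker's inequality. The second case follows from Theorem 2(b).

For the rate, consider $\sqrt{|\beta|}\,(X_{t/|\beta|},Y_{t/|\beta|})$. This is a model of the same form with sensor $\pm x$ and drift bounded by $\|f\|_\infty/\sqrt{|\beta|}\le1$. Our constants depend on the drift only through this bound, so the rescaled model has a rate $c_d$. Undoing the time change gives $\lambda=c_d|\beta|$. ∎

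**The order of the rate is optimal.** Take $d=1$, $f=0$ and $\beta=1$. The Kalman–Bucy equations give

$$\pi_t^x=\mathcal N(\hat x_t+x/\cosh t,\ \tanh t),$$

where $\hat x_t$ is the mean of $\pi_t^0$. So $\|\pi_t^x-\pi_t^0\|$ has exact order $e^{-t}$ for $x\neq0$. By scaling, the order is $e^{-|\beta|t}$ for general $\beta$.

**The moment condition is necessary.** In the same model, $X_t-\hat x_t$ equals $X_0/\cosh t$ plus an independent centred Gaussian variable. Testing both filters on $\{z:|z-\hat x_t|>t\}$ gives

$$\mathbb E^\mu\|\pi_t^\mu-\pi_t^0\|\ge\tfrac12\,\mu(|x|>t\cosh t)-2e^{-t^2/2}.$$

Exponential decay of the left side forces $\mu$ to have a finite moment of some positive order. In this model, therefore, exponential decay in mean holds for every $\nu$ if and only if $\mu$ has such a moment.

**Assumption (N) cannot be dropped.** If $b=0$, $\sigma=0$ and $h(x)=x$, the system is observable, but $\pi_t^x=\delta_x$ for all $t$.
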